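# Graph Isomorphism for Minor-Free Graphs in Time Quasipolynomial in the Excluded Minor

Claude

*Autonomous unpublished manuscript*

**Abstract**

A canonical form of an $n$-vertex graph with no $K_h$ minor can be computed in time $2^{(\log h)^{O(1)}}n^{O(1)}$, where both hidden constants are absolute.

The best earlier bounds for isomorphism of these graphs were $n^{(\log h)^{O(1)}}$, and a fixed-parameter bound whose dependence on $h$ was not known to be computable. Our result improves both. It also extends Babai's quasipolynomial bound for general graphs, which is the case $h=n+1$.

The proof shows that a connected part with much symmetry always lies behind a small cut. It does not use the graph minor structure theorem.

## 1 Introduction

### 1.1 Graph Isomorphism and its Parameters

No polynomial-time algorithm for graph isomorphism is known. Babai [1, 2] decides the problem, and computes canonical forms, in time $2^{(\log n)^{O(1)}}$. A recent preprint [15] announces time $n^{O(\log n)}$ for the decision problem.

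Much more is known for restricted classes. Planar graphs can be handled in linear time [16], and graphs of Euler genus $g$ in time $n^{O(g)}$ [10, 25]. Kawarabayashi [17] gave a linear-time algorithm for each fixed $g$, and Neuen [27] obtained time $2^{O(g^4\log g)}n^{O(1)}$. For tree-width $k$, fixed-parameter tractability was proved in [20], and the dependence on $k$ was reduced to $2^{k(\log k)^{O(1)}}$ in [13].

### 1.2 Graphs with an Excluded Minor

Each of these classes excludes some $K_h$ as a minor. Ponomarenko [28] solved the problem in polynomial time for fixed $h$. Grohe, Neuen and Wiebking [14] obtained time $n^{(\log h)^{O(1)}}$. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [21] made the exponent of $n$ independent of $h$, but with no computable bound on the remaining factor. Neuen [27] asked for a better dependence on $h$, for instance an exponential one.

In outline, our algorithm resembles that of [17]. There, a graph either has few embeddings, or its flexibility is confined by short non-contractible curves. The algorithm cuts along such curves canonically, marks the cut vertices, and recurses.

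A minor-free graph comes with no surface, so we measure flexibility by the sizes of colour classes. The difficulty is that these sizes can grow gradually. For example, take a binary tree and join each level into a cycle. The graph is planar, colour refinement does not split the levels, and their sizes double at each step. We prove that such growth is impossible once the small classes are orbits of a group.

### 1.3 Our Main Result

**Theorem 1.1.** *There is a deterministic algorithm that, given $h$ and a vertex-coloured $n$-vertex graph $G$ with no $K_h$ minor, computes a canonical form of $G$ in time $2^{(\log h)^{O(1)}}n^{O(1)}$.*

A canonical form is a copy of $G$ on $[n]=\{1,\dots,n\}$ that depends only on $h$ and the isomorphism type of $G$. Thus isomorphism can be decided in the same time.

The running time is polynomial for $h\le 2^{(\log n)^\varepsilon}$, for an absolute $\varepsilon>0$. The theorem also improves the dependence on genus and on tree-width quoted above. A polynomial dependence on $h$ would put graph isomorphism in P.

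We use Babai's algorithm as a subroutine, and we use consequences of the classification of finite simple groups. No exponent has been optimized.

### 1.4 Basic Definitions

Logarithms are binary, and $\mathrm{qp}(k)$ denotes a bound of the form $2^{(\log 2k)^{O(1)}}$. Throughout, $G$ has no $K_h$ minor. We may assume that $G$ is connected and that $h$ exceeds any given absolute constant. Put
$$d=h^2,\qquad q=2d+1,\qquad p=2q^2.$$
Every minor of $G$ has at most $d$ times as many edges as vertices [18].

We write $N(W)$ for the neighbours of $W$ outside $W$, and $N[W]=W\cup N(W)$. A *separation* $(A,B)$ covers the vertex set and has no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$.

We use Menger's theorem in augmenting form. Given $r$ disjoint $A$–$B$ paths in a digraph, either $r$ vertices meet all $A$–$B$ paths, or there are $r+1$ disjoint $A$–$B$ paths whose first and last vertices include the old ones.

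A partition of $V(G)$ is *equitable* if, for all classes $X,Y$, every vertex of $X$ has the same number of neighbours in $Y$. Its *quotient* $Q$ is the graph on the classes in which two classes are adjacent if an edge joins them. A *lift* of a path or tree of $Q$ selects one vertex from each of its classes, so that its edges become edges of $G$.

A *random lift* of a path starts at a uniform vertex of the first class and repeatedly moves to a uniform neighbour in the next class. Each of its vertices is uniform in its class. Hence:

> **(L)** If all classes of a path have size at least $m$, a random lift meets a set $S$ with probability at most $|S|/m$. In particular, if the first class $X$ is a smallest one and $S$ meets every lift starting in $X'\subseteq X$, then $|S|\ge|X'|$.

Groups act on the right, and $\Gamma_{(A)}$ is the pointwise stabilizer of $A$. By Cameron [4] and Maróti [23], there is a bound $E(k)=k^{O(\log k)}$, which we take to be at least $\max(k^3,360)$, with the following property.

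> **(C)** A primitive group of degree at most $k$ has order at most $E(k)$, or it lies between $\mathrm{Alt}(b)^r$ and $\mathrm{Sym}(b)\wr\mathrm{Sym}(r)$, acting on $r$-tuples of equal-sized subsets of $[b]$. In the second case $5\le b\le k$, $r\le\log k$, and $\mathrm{Alt}(b)^r$ has index at most $E(k)$.

### 1.5 Tight sets, blocks and pieces

The following decomposition is a variant of the use of improved graphs and clique separators in [20].

A set $S$ is *tight* if no two of its vertices can be separated by deleting at most $|S|$ other vertices. Subsets of tight sets are tight. For $\beta\ge2$, let $G_\beta$ join two vertices unless a tight set of size at most $\beta$, containing neither, separates them. The *$\beta$-blocks* are the maximal cliques of $G_\beta$. The *pieces* are $V(G)$ and the components of $G-B$, over all $\beta$-blocks $B$.

**Lemma 1.2.**

1. *There are at most $n$ $\beta$-blocks, and they can be found in polynomial time.*
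2. *Every piece $Y$ has $|N(Y)|\le\beta$, and some $\beta$-block $B$ satisfies $N(Y)\subsetneq B\subseteq N[Y]$.*
3. *Every $\beta$-block $B$ has a vertex $v$ such that at most $6d\beta$ other vertices meet all paths from $v$ to $B-v$.*

**Proof.** Let $S_1,S_2$ be tight minimal separators with $|S_1|\le|S_2|$. Then $S_1$ separates no two vertices of $S_2$. So $S_2$ avoids a component of $G-S_1$ with neighbourhood $S_1$, and hence separates no two vertices of $S_1$. Thus every tight minimal separator of size at most $\beta$ is a clique of $G_\beta$.

It follows that any two nonadjacent vertices of $G_\beta$ are separated in $G_\beta$ by a clique. So $G_\beta$ is chordal and has at most $n$ maximal cliques. To compute it, for each $j\le\min(\beta,n)$ join all pairs that $j$ vertices cannot separate in $G$. The tight minimal separators of size $j$ are among the clique minimal separators of this graph, which can be listed in polynomial time [19].

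The second assertion is clear for $Y=V(G)$. Let $Y$ be a component of $G-B'$ for a block $B'$. Let $Y^*\supseteq Y$ be the component of $G_\beta-B'$, with neighbourhood $S$ in $G_\beta$. By chordality, some $y\in Y^*$ is adjacent in $G_\beta$ to all of $S$. Some $u\in B'$ is not adjacent to $y$, and a tight set of size at most $\beta$ separating them contains $S$. So $N(Y)\subseteq S$ is tight and has size at most $\beta$. This forces $Y^*=Y$ and $S=N(Y)$. Any block containing $S+y$ is as required.

For the third assertion, join two vertices of $B$ if they are adjacent, or if both have a neighbour in one component of $G-B$. In the latter case fix such a component as a witness. Following [8], keep each vertex of $B$ independently with probability $1/\beta$. Keep an edge if its ends are kept and no other neighbour of its witness is. This has probability at least $1/(3\beta^2)$, and what is kept is a minor of $G$. So there are at most $3d\beta|B|$ edges. Take a vertex $v$ of minimum degree, and its neighbours. ∎

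## 2 Overview of our algorithm

### 2.1 Structural results

Our first result separates large classes from small ones.

**Theorem 2.1.** *There is an absolute integer $c\ge10$ such that the following holds with $f(\sigma)=\sigma(h\log 2\sigma)^c$. Take an equitable partition of $G$, an integer $\sigma\ge1$, and a connected set $L$ of classes, each of size more than $p\sigma$. Then at most $f(\sigma)$ vertices meet every path from a class of $L$ to a class of size at most $\sigma$.*

If there is no such cut, we find a large flow in the quotient. Somewhere this flow leaves a huge class, passes through much smaller classes, and enters another huge class. There, many pairs of paths can exchange places. Grids on both sides let us sort $h$ paths, which gives a $K_h$ minor. The proof occupies Sections 3–5.

Now let $\pi$ be an equitable partition. Let $\Delta$ be a group of permutations of its classes that preserves their sizes and the numbers of neighbours between them. For $\Delta'\le\Delta$, a *$\Delta'$-class* is the union of a $\Delta'$-orbit of classes. The $\Delta'$-classes again form an equitable partition. Passing from $\Delta$ to $\Delta'$ divides the size of the class of a vertex by at most $|\Delta:\Delta'|$.

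**Theorem 2.2.** *There are integers $p\le t_0<t_1<t_2<t_3<t_4=\mathrm{qp}(h)$, with $t_1=t_0^4$ and $t_3=t_2^4$, such that the following holds. Suppose every $\Delta$-class of size at most $t_4$ consists of singletons of $\pi$. Let $Z$ be a union of $\Delta$-classes of size more than $t_4$, with $G[Z]$ connected.*

*Then, for some $i\in\{0,2\}$, there is a connected set $Z'\supseteq Z$ such that $Z'$ is a union of $\Delta$-classes of size more than $t_{i+1}$, and $N(Z')$ is tight and has size at most $qt_i$.*

We prove this in Section 6 by applying Theorem 2.1 to subgroups of $\Delta$.

### 2.2 How are the structural results used?

They keep all orbits small. To exploit this, we use the language of labeling cosets and objects from [3, 32].

A *labeling coset* on a set $D$ is a set $\Lambda=\lambda\Gamma$ of bijections $D\to[|D|]$, where $\Gamma\le\mathrm{Sym}(|D|)$. Its *width* is the largest size of an orbit of $\Gamma$. A *token* on $D$ is a string together with a labeling coset on a subset of $D$. Points and strings are special cases. An *object* is built from tokens by forming tuples and multisets, and is stored as an acyclic digraph. A bijection $\lambda$ carries an object $O$ to an object $O^\lambda$.

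To *refine $\Lambda$ by $O$* is to select one image $O^*$ among the $O^\lambda$ with $\lambda\in\Lambda$, and to replace $\Lambda$ by $\{\lambda\in\Lambda:O^\lambda=O^*\}$. The selection may depend only on $\Gamma$ and on the set of these images.

**Theorem 2.3.** *If $\Lambda$ and all tokens in $O$ have width at most $k$, then $\Lambda$ can be refined by $O$ in time $\mathrm{qp}(k)(|D|+|O|)^{O(1)}$.*

The closest published results have a factor $2^{O(k)}$ [32], or a polylogarithmic exponent on the size of the object [26, 34]. We prove Theorem 2.3 in the appendix.

### 2.3 The steps of the algorithm

**Step 1.** Compute the blocks and pieces for $\beta=qt_2$. Treat the pieces in order of increasing size.

**Step 2.** For the current piece, choose a block and two marked vertices, in all possible ways.

**Step 3.** Maintain a labeling coset of small width on a set $D$. Refine it by the outcome of colour refinement, and add all small classes to $D$. Repeat until nothing is added.

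**Step 4.** Cut at $D$, and recurse on the components that meet the block.

**Step 5.** Glue the answers together.

Theorem 2.2 shows that, for a suitable choice in Step 2, the recursion never stalls. Details are in Section 7.

## 3 Lifts of trees

In Sections 3 and 5 an equitable partition is fixed. The next lemma, and the case $\sigma=1$ of the one after it, are essentially from [14]. We include short proofs.

**Lemma 3.1.** *Let $L$ be a connected set of classes, each of size at least $m$, and let at most $q$ of them be given. Then the union of $L$ contains at least $m/(2q)$ disjoint connected sets, each meeting all given classes.*

**Proof.** Take a minimal subtree $T$ of $Q[L]$ containing the given classes. Its *nodes* are the given classes and the classes of degree at least three. They divide $T$ into fewer than $2q$ paths, called *segments*. Root $T$ at a node.

Suppose $T$ has $r<m/(2q)$ disjoint lifts, and let $U_X$ be the set they use in a node $X$. Call $x\in X\setminus U_X$ *good* if the subtree below $X$ has $r+1$ disjoint lifts that use $U_X+x$ in $X$, and *bad* otherwise. We claim that the proportion of bad vertices in $X$ is at most $r/m$ times the number of segments below $X$.

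This is clear at a leaf. Consider a segment from $X$ down to $X'$. Let $A$ be the set of $x\notin U_X$ for which no $r+1$ disjoint lifts of the segment join $U_X+x$ to $U_{X'}$ plus a good vertex. By the augmenting form of Menger's theorem, $r$ vertices meet all lifts that start in $U_X\cup A$ and do not end at a bad vertex. By (L), $|A|/|X|$ is at most $r/m$ plus the bad proportion of $X'$. Summing over the segments leaving $X$ proves the claim.

So the root has a good vertex, and $T$ has $r+1$ disjoint lifts. ∎

**Lemma 3.2.** *Let $L$ be a connected set of classes, each of size more than $p\sigma$. Then fewer than $q$ classes outside $L$ meet every path of $Q$ from $L$ to a class of size at most $\sigma$.*

**Proof.** Otherwise $Q-L$ has disjoint paths $P_1,\dots,P_q$, each from a neighbour of $L$ to a class of size at most $\sigma$. The classes of $P_i$ induce a graph with at most $\sigma$ components. By Lemma 3.1, the union of $L$ contains $q\sigma$ disjoint connected sets, each adjacent to one of these components for every $i$. Contraction gives a minor with at most $2q\sigma$ vertices and at least $q^2\sigma>2dq\sigma$ edges, a contradiction. ∎

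## 4 Switches and clique minors

We need a rooted form of the polynomial grid theorem [5].

**Theorem 4.1.** *There is a polynomial $\theta$ with the following property. Let $X,U$ be vertex sets of a graph, with $|U|\le k$. Suppose that deleting at most $\theta(k)$ vertices always leaves a component with more than two thirds of $X$. Suppose also that no separation $(A,B)$ of order less than $|U|$ has $U\subseteq A$ and more than two thirds of $X$ in $B\setminus A$. Then there is a $k\times k$ grid minor in which the vertices of $U$ lie in distinct branch sets of the first row.*

This combines two known results. A theorem of Thilikos and Wiederrecht, stated as Proposition 2.5 in [11], gives a grid minor of order $3k^2+1$ controlled by the tangle of $X$. Statement 2.1 of Marx, Seymour and Wollan [24] then attaches $U$ to a subgrid.

Let $H_1,H_2$ be disjoint subgraphs. A *switch* consists of four distinct *terminals* $a,a'\in H_1$ and $b,b'\in H_2$, and two disjoint connected sets $S,S'$ outside $H_1\cup H_2$. Each of $a,a'$ has neighbours in both $S$ and $S'$, while $b$ has a neighbour in $S$ and $b'$ has one in $S'$. So a switch can join $\{a,a'\}$ to $\{b,b'\}$ in either way, by two disjoint connected sets that are adjacent.

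A *page* is a grid minor with more than $h$ rows whose terminals lie in distinct branch sets of the first row.

**Lemma 4.2.** *Suppose a graph has $M=h^{48}$ disjoint switches. Suppose that in each $H_i$ their terminals lie either in one page, or in two disjoint pages, each with one terminal of every switch. Then the graph has a $K_h$ minor.*

**Proof.** If $H_i$ has one page, each switch spans an interval of its first row. Among $m$ intervals, at least $\sqrt m$ are pairwise disjoint or pairwise intersecting. In the second case, a cut between two columns gives two pages, each with one terminal of every retained switch.

Do this on both sides, and then apply the Erdős–Szekeres theorem twice. We retain $h^3$ switches that appear in the same order, up to reversal, in any three prescribed pages.

**Case A.** *One side has two pages.* Take pages 1 and 2 on opposite sides, and a further page 3. Form $h$ consecutive groups of $h$ switches. Join group $j$ to group $j+1$ by $h$ nested paths, in page 1 for odd $j$ and in page 2 for even $j$.

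This gives $h$ disjoint connected sets. Each contains one switch of every group, apart from that switch's two unused terminals. In page 3, connect the terminals of each group along the first row. We obtain a $K_{h,h}$ minor, and hence a $K_h$ minor.

**Case B.** *Each side has one page, with disjoint intervals.* Form $\binom h2$ consecutive groups of $h-1$ switches. Run $h$ disjoint paths through all groups, joining consecutive groups by nested paths on alternating sides. If alternate groups are read backwards, these connections preserve the order of the $h$ paths.

In each group, let two neighbouring paths share a switch and exchange places, and let every other path use a switch alone. We can reverse the order with $\binom h2$ exchanges. Then every two paths share a switch, and there they can be extended to adjacent branch sets. ∎

## 5 Cutting off large classes

We use the confluent flow theorem of Chen et al. [7]. Suppose demands in a digraph can be routed fractionally to $k$ sinks, with at most one unit passing through each vertex. Then they can be routed so that every vertex forwards all its flow along one edge, and every sink receives at most $1+\ln k$.

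**Proof of Theorem 2.1.** Put $\tau=p\sigma$, $M=h^{48}$ and $\theta=\theta(2M)$. Let $\sigma_2\ge\tau$ be the least integer such that, with $\sigma_1=p\sigma_2$ and $\lambda=1+\ln\sigma_1$,
$$\frac{\sigma_2}{8\lambda}\ge 2\tau(12d+1)^4M.$$
Put
$$\delta=\frac1{48p\lambda},\qquad \kappa=\frac{80d\theta\sigma_1}{\delta},\qquad F=\Big\lceil\frac{2\kappa\log2\kappa}{\delta}\Big\rceil.$$
Then $q^2F\le f(\sigma)$ for a suitable absolute $c$.

Suppose the theorem fails. By max-flow min-cut, $Q$ has $q^2F$ paths from $L$ to classes of size at most $\sigma$, with each class $X$ on at most $|X|$ of them. Choosing the flow acyclic, we may order the classes so that all these paths are increasing.

**(1)** *There are disjoint subgraphs $H_1,H_2$, classes $C_i\subseteq H_i$ of size at least $F$, and paths $P,P'$ of $Q$ from $C_1$ to $C_2$, with the following properties.*

- *The interiors of $P$ and $P'$ are disjoint from each other and from $H_1\cup H_2$. The smallest class on each has size in $(\sigma_2,\sigma_1]$.*
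- *Let $\mu$ be the uniform probability measure on $C_i$. For every $S\subseteq V(H_i)$, at most $\tau$ components of $H_i-S$ together have measure at least $1-|S|/F$.*

*Proof.* Let $L_0$ be the component containing $L$ among the classes of size more than $\tau$. By Lemma 3.2, some class $X_1\notin L_0$ lies on $qF$ paths. Keep only these. Since $|X_1|>\tau$, each passes through a class of size at most $\tau$ before $X_1$.

Let $L_1$ be the component containing $X_1$ among the classes of size more than $\sigma_1$. Follow each path from $X_1$ to its next class of size at most $\sigma_2$. By Lemma 3.2, some class $X_2\notin L_1$ lies on $F$ of these subpaths. Keep only these $F$ paths.

The classes from $X_1$ to $X_2$ that lie on all $F$ paths have size at least $F>\sigma_1$. Choose two consecutive ones with $C_1\in L_1$ and $C_2\notin L_1$. They are not adjacent, and no single class separates them in the union of the subpaths between them. So this union contains two internally disjoint paths $P,P'$. All their classes have size more than $\sigma_2$. Each of $P,P'$ leaves $L_1$, so it has a class of size at most $\sigma_1$.

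Let $H_1$ be induced by the classes up to $C_1$ in our order, and $H_2$ by the classes from $C_2$ on. Each of the $F$ paths has a subpath in $H_i$ from $C_i$ to a class of size at most $\tau$. A random lift of a random one of these visits any given vertex with probability at most $1/F$. So for some subpath, a random lift avoids $S$ with probability at least $1-|S|/F$. Such lifts end in at most $\tau$ components of $H_i-S$. □

**(2)** *Each $H_i$ has at most $\tau$ disjoint connected subgraphs, called clusters, of total measure at least $1-2\delta$. Each cluster has measure at least $\delta/\tau$, and each separation $(A,B)$ of a cluster has order at least $\kappa\min(\mu(A),\mu(B))$.*

*Proof.* This is the usual well-linked decomposition (cf. [6]). Start with $S=\emptyset$. While a component of $H_i-S$ has a separation violating the inequality, add $A\cap B$ to $S$.

Every vertex has measure at most $1/(2\kappa)$. So $|A\cap B|$ is less than $2\kappa$ times the measure of the lighter of $A\setminus B$ and $B\setminus A$. Charge it to that set, in proportion to measure. A vertex is charged only while its component has measure more than $1/\kappa$, and each charge at least halves that measure. Hence $|S|\le2\kappa\log2\kappa\le\delta F$ at the end.

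Take the components given by (1), and discard those of measure less than $\delta/\tau$. □

A separation $(A,B)$ of a cluster $J$ is *light* if $\mu(A)\le\mu(J)/2$. By (2), it then satisfies $\mu(A)\le|A\cap B|/\kappa$.

A set $U\subseteq C_i$ is *free* if it lies in the clusters and, for each cluster $J$:

- $|U\cap J|\le\kappa\mu(J)/10$;
- no light separation $(A,B)$ of $J$ of order less than $|U\cap J|$ has $U\cap J\subseteq A$.

Subsets of free sets are free, as one sees by adding the omitted vertices to $A$. A vertex $x\in C_i$ is *blocked* by $U$ if $x\in U$ or $U+x$ is not free.

**(3)** *A free set of size at most $4d\sigma_1$ blocks a set of measure at most $3\delta$.*

*Proof.* Consider a cluster $J$ and put $u=|U\cap J|$. If $u+1>\kappa\mu(J)/10$, then $u\ge1$ and $\mu(J)\le20u/\kappa$.

Otherwise, every blocked vertex of $J$ lies in the side $A$ of a light separation of order $u$ with $U\cap J\subseteq A$. Take two such separations $(A,B)$ and $(A',B')$. By freeness, $(A\cap A',B\cup B')$ has order at least $u$. By submodularity, $(A\cup A',B\cap B')$ has order at most $u$. It is light, because $\mu(A\cup A')\le2u/\kappa$. So one such side contains all blocked vertices of $J$, and they have measure at most $u/\kappa$.

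The total is at most $2\delta+20|U|/\kappa\le3\delta$. □

**(4)** *There are at least $\sigma_2/(8\lambda)$ disjoint switches whose terminals form a free set in each of $C_1,C_2$.*

*Proof.* Let $Y$ be a smallest class of $P$. Give each vertex of $C_1$ demand $|Y|/|C_1|$, and route it along $P$ to $Y$ by the random lift. At most one unit passes through each vertex.

The confluent flow theorem gives a map $\varphi:C_1\to Y$ whose fibres have measure at most $\lambda/\sigma_2$. It also gives disjoint trees $T_y\ni y$, lying in the classes of $P$ after $C_1$ and up to $Y$, such that each $x\in C_1$ has a neighbour in $T_{\varphi(x)}$. Define $Y'$, $\varphi'$ and $T'_z$ in the same way from $P'$.

Partition $C_1$ into *cells* according to the pair $(\varphi(x),\varphi'(x))$. The cells correspond to the edges of a minor on $Y\cup Y'$, so there are at most $2d\sigma_1$ of them. Choose a maximal free set with at most two vertices in each cell. A cell with fewer than two chosen vertices is entirely blocked. By (3), the remaining cells have total measure at least $1/2$.

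Among the pairs $(y,z)$ of the remaining cells, take a maximal matching, say of size $m$. Each remaining cell shares an end with the matching. So $2m\lambda/\sigma_2\ge1/2$, that is, $m\ge\sigma_2/(4\lambda)$.

Take as many disjoint lifts as possible of the part of $P$ from $Y$ to $C_2$, starting at matched vertices and ending in a free set. Let $r$ be their number. By the augmenting form of Menger's theorem, $r$ vertices meet every lift from a matched vertex to an unblocked vertex. By (L) and (3), $m/|Y|\le r/|Y|+3\delta$. So at most $3\delta\sigma_1$ matched vertices of $Y$ get no path.

Do the same along $P'$, keeping the set of all ends free. At least $m-6\delta\sigma_1\ge\sigma_2/(8\lambda)$ matched pairs get both paths. For each such pair, the two chosen vertices of its cell, the two trees and the two paths form a switch. □

**(5)** *Some $M$ of these switches have each of $a,a',b,b'$ in the same respective cluster.*

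*Proof.* Fix two of the four roles. Join two distinct clusters if some switch has its terminals of these roles in them. This graph is a minor of $G$. (For the roles $b,b'$, contract only the clusters of $H_2$, and connect through $a$.)

The union of the six graphs therefore has at most $2\tau$ vertices and is $12d$-degenerate. The clusters of a switch form a clique in it. So at most $2\tau(12d+1)^4$ quadruples of clusters occur, and the choice of $\sigma_2$ gives (5). □

By (2), a set that leaves no component with more than two thirds of the measure of a cluster $J$ has size at least $\kappa\mu(J)/3>\theta$. So Theorem 4.1 applies in $J$, with $X=C_i\cap J$, with $k=2M$, and with $U$ the terminals of our $M$ switches in $J$. This gives the pages required by Lemma 4.2. Hence $G$ has a $K_h$ minor, a contradiction. ∎

## 6 A gap in the class sizes

We first show that, in a very large action of a group of small degree, many subsets can be fixed at a moderate cost in index.

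**Lemma 6.1.** *Put $E=E(k)$, $\ell=\lceil 1+\log E\rceil\lceil\log k\rceil$ and $R=2^j$. Let $\Gamma\le\mathrm{Sym}(k)$ act transitively on a set of size $x>(RE^j)^\ell$. Then some subgroup of index at most $x^2(x+kE)^j$ leaves invariant each of $R$ disjoint nonempty subsets of equal size.*

**Proof.** Put $\Gamma_0=\Gamma$, and let $\Gamma_{i+1}$ be the intersection of the maximal normal subgroups of $\Gamma_i$. Each $\Gamma_i/\Gamma_{i+1}$ is a direct product of simple groups, and the construction commutes with epimorphisms.

By (C), the series of a primitive group of degree at most $k$ ends within $\lceil1+\log E\rceil$ steps. Apply this to a primitive action on blocks in each nontrivial orbit on $[k]$. After that many steps, the sizes of these orbits have at least halved. So $\Gamma_\ell=1$. Also by (C), each composition factor of $\Gamma$ has order at most $E$ or is $\mathrm{Alt}(b)$ with $7\le b\le k$.

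In the given action, some $\Gamma_i$-orbit splits into $y>RE^j$ orbits of $\Gamma_{i+1}$. The stabilizer of this $\Gamma_i$-orbit has index at most $x$. Let $P$ be the group it induces on the $y$ smaller orbits.

Then $P$ has a transitive normal subgroup $M$ that is a direct product of simple groups, at most $k$ of them nonabelian. The abelian part of $M$ is central, hence semiregular, and so has order at most $y$. Let $\Sigma$ consist of:

- the abelian part of $M$;
- the 3-cycles of the factors $\mathrm{Alt}(b)$ with $b\ge7$;
- all elements of the other nonabelian factors.

This set is closed under conjugation by $P$, and $|\Sigma|\le x+kE$.

Fix a point $\omega$ of the action of $P$. We select pairwise commuting members of $\Sigma$, generating a group $U$, until $|\omega^U|\ge R$. Suppose fewer than $j$ have been selected and $|\omega^U|<R$. The members of $\Sigma$ that commute with $U$ generate a subgroup of index at most $E^j$ in $M$. Its orbit of $\omega$ has more than $R$ points. So one of these members moves $\omega^U$, necessarily to a disjoint orbit of $U$. Selecting it at least doubles $|\omega^U|$. Hence $j$ selections suffice.

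The elements of $P_\omega$ that centralize $U$ fix $\omega^U$ pointwise. They form a subgroup of index at most $y|\Sigma|^j$ in $P$. Its preimage in $\Gamma$ is as required. ∎

**Proof of Theorem 2.2.** Put $t_0=f(1)$ and $k=t_1=t_0^4$. Let $R=2^j$ be the least power of two that is at least $h^{c+1}$. With $E,\ell$ as in Lemma 6.1, put
$$t_2=\lceil f(p)(RE^j)^\ell\rceil,\qquad t_3=t_2^4,\qquad t_4=\lceil p\,t_3^3(t_3+kE)^j\rceil.$$
These numbers are $\mathrm{qp}(h)$. Since $h$ is large, $f(\sigma)<R\sigma$ for all $\sigma\le t_3$.

For $i\in\{0,2\}$, let $L_i$ be the component containing $Z$ among the $\Delta$-classes of size more than $t_i$.

**(1)** *For some $i\in\{0,2\}$, all classes of $L_i$ have size more than $t_{i+1}$.*

*Proof.* Suppose not, and let $X_i$ be a smallest class of $L_i$. Then $t_i<|X_i|\le t_{i+1}$, and $\Delta$ permutes the vertices of $X_i$. By (L), separating a subset $X'$ of $X_i$ from any $\Delta$-class in $Z$ requires at least $|X'|$ vertices.

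Let $N$ be the kernel of $\Delta$ on $X_0$. If all $N$-classes in $Z$ had size more than $p$, then Theorem 2.1 would separate $X_0$ from $Z$ by $f(1)<|X_0|$ vertices. So some $N$-class in $Z$ has size at most $p$. Since $N$ is normal, a whole $\Delta$-class $C\subseteq Z$ consists of such $N$-classes.

Apply Theorem 2.1 again, with $\sigma=p$. An $N$-orbit in $X_2$ of size more than $p^2$ can be separated from $C$ by $f(p)$ vertices. So all $N$-orbits in $X_2$ have size at most $f(p)$.

Thus $\Delta/N\le\mathrm{Sym}(k)$ acts transitively on more than $(RE^j)^\ell$ orbits of $N$ in $X_2$. Lemma 6.1 gives a subgroup $\Delta'\le\Delta$ and $R$ disjoint $\Delta'$-invariant subsets of $X_2$ of a common size $\sigma$. By the choice of $t_4$, every $\Delta'$-class in $Z$ has size more than $pt_3\ge p\sigma$. Theorem 2.1 now separates these $R\sigma$ vertices from $Z$ by $f(\sigma)<R\sigma$ vertices, a contradiction. □

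Take $i$ as in (1), and let $Z'$ be the union of $L_i$. It is connected, since each of its vertices has a path to $Z$ inside $Z'$. The classes adjacent to $L_i$ have size at most $t_i$, and by Lemma 3.2 there are fewer than $q$ of them. So $|N(Z')|\le qt_i$.

Let $s,s'\in N(Z')$. Their common stabilizer has index at most $t_i^2$, so its classes in $Z'$ have size more than $t_i^2>qt_i$. Some path of these classes joins a class adjacent to $s$ to one adjacent to $s'$. By (L), no $qt_i$ vertices meet all its lifts. So $N(Z')$ is tight. ∎

## 7 Details and Correctness of our Algorithm

A *description* of $W\subseteq V(G)$ is a token $(s,C)$, where $s$ encodes a coloured graph on an initial segment of the integers and $C$ is a labeling coset on $N(W)$. We require that every member of $C$ extends to an isomorphism from $G[N[W]]$ to $s$. We compute a description of every piece.

**Step 2.** Let $Y$ be the current piece. Choose a block $B$ with $N(Y)\subsetneq B\subseteq N[Y]$, and vertices $v_0,v_2\in V(G)$. The components of $G-B$ inside $Y$ are the *children*. They are smaller pieces, so they already have descriptions. For a vertex set $X$, let $X^+$ consist of $X$ and the neighbours of all children that meet $X$.

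To *adjoin* a set to a pair $(D,\Lambda)$, add its new vertices to $D$ and give them the next free labels in all possible ways. Starting with $D=\emptyset$, adjoin $\{v_0\}$, $\{v_2\}$, $\{v_0,v_2\}^+$ and $N(Y)$, in this order. We shall always have $D=D^+$. Make the initial call with $(D,\Lambda)$ and $Z=V(G)$.

**Step 3.** A call receives $(D,\Lambda)$ and $Z$. Let $c_0(v)$ record the colour of $v$, its membership in $B$ and in $Z$, and, if $v\in D$, the point $v$ itself. Let $c_{i+1}(v)$ consist of $c_i(v)$ and the multiset of $c_i(w)$ over the neighbours $w$ of $v$. These are objects on $D$ of polynomial size. Refine $\Lambda$ by the multiset of all $c_n(v)$.

The values of $c_n$ define an equitable partition $\pi$ in which the vertices of $D$ are singletons. The group $\Delta=\Lambda\Lambda^{-1}\le\mathrm{Sym}(D)$ acts on $\pi$ as in Section 2.1. Order the $\Delta$-classes by the least image under $\Lambda$ of a value of $c_n$ that occurs in them. In this order, adjoin $X^+$ for every $\Delta$-class $X$ outside $D$ of size at most $t_4$. This includes classes outside $Z$.

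Repeat Step 3 until there is no such class. The width of $\Lambda$ never exceeds $(\beta+1)t_4$.

**Step 4.** If now $D\cap Z=\emptyset$, the choice made in Step 2 *fails* and is abandoned. Otherwise, make a recursive call with $(D,\Lambda)$ for each component $Z'$ of $G[Z\setminus D]$ that meets $B$. That call returns a description of
$$W(Z')=(Z'\cap B)\cup\bigcup\{\text{children contained in }Z'\}.$$
Since $D=D^+$ and $N(Y)\subseteq D$, all neighbours of $W(Z')$ lie in $B\cap D$.

**Step 5.** The current call must describe $W=W(Z)$, or $W=Y$ if it is the initial call. The set $W$ consists of $W\cap B\cap D$, the sets $W(Z')$, and some remaining children. Each remaining child meets $D$ or is a component of $G-D$, so its neighbours lie in $B\cap D$. Call the sets $W(Z')$ and the remaining children the *parts*. Each part has a description, and its neighbours lie in
$$U=N(W)\cup(W\cap B\cap D)\subseteq D.$$

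Refine $\Lambda$ by the object $O$ consisting of $N(W)$, the coloured graph $G[U]$, and the multiset of descriptions of the parts. Build a graph $s$ from $O^*$ as follows. Renumber the image of $U$ in increasing order, with the image of $N(W)$ first. Then take the descriptions in $O^*$ in sorted order, and attach a copy of each graph along the least labeling in its coset.

Every labeling that $\Lambda$ induces on $N(W)$ extends to an isomorphism from $G[N[W]]$ to $s$. So these labelings and $s$ form a description of $W$.

Each choice in Step 2 that does not fail yields a description of $Y$. To merge them, refine the coset of all labelings of $N(Y)$ by the set of these descriptions. Then build $s$ as above from the first description in the selected image.

**Time Complexity.** There are $O(n^2)$ pieces and at most $n^3$ choices for each. For one choice, the sets $D\cap Z$ of different calls are disjoint. So there are $O(n)$ calls, each with $O(n)$ refinements. All widths are $\mathrm{qp}(h)$. By Theorem 2.3, the total time is $\mathrm{qp}(h)n^{O(1)}$.

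**Correctness.** Every step commutes with isomorphisms of $G$. So the description of the piece $V(G)$ is a canonical form. It remains to show that, for each piece, some choice does not fail.

A block $B$ exists by Lemma 1.2. Put $B_2=B$, and let $B_0\supseteq B$ be a $qt_0$-block. For $i\in\{0,2\}$, let $v_i\in B_i$ be the vertex given by Lemma 1.2(3).

Suppose this choice fails at a call with set $Z$. This is not the initial call. So $Z$ is connected and contains a $\Delta$-class $C\subseteq B$. All $\Delta$-classes of size at most $t_4$ lie in $D$, and $Z$ avoids $D$. Thus Theorem 2.2 gives $i$ and $Z'\supseteq Z$.

The vertex $v_i$ is a $\Delta$-class by itself, so $v_i\notin Z'$. The set $N(Z')$ is tight and has size at most $qt_i$, so it does not separate two vertices of $B_i$. Since $C\subseteq B_i\cap Z'$, we get $v_i\in N(Z')$.

Take a path of $\Delta$-classes in $Z'$ from a class adjacent to $v_i$ to $C$. By (L), meeting all its lifts requires more than $t_{i+1}>6dqt_i$ vertices. Each lift gives a path from $v_i$ to $B_i-v_i$. This contradicts the choice of $v_i$, and proves Theorem 1.1. ∎

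## 8 Appendix

We prove Theorem 2.3. Here $n=|D|$. Identify $D$ with $[n]$ by a member of $\Lambda$, so that $\Lambda$ becomes a group $\Gamma\le\mathrm{Sym}(n)$ with orbits of size at most $k$.

We use standard algorithms for permutation groups [33]. We also use canonical generating sets [32], so that a deterministic choice made from a group depends only on that group. To "find" something means to compute it in time $\mathrm{qp}(k)n^{O(1)}$.

### 8.1 Few tokens

Babai [2] computes the canonical image of a string under a permutation group of degree $m$, and the coset leading to it, in time $\mathrm{qp}(m)$. Treating the orbits one after another, we can therefore refine by a subset of $[n]$ in time $\mathrm{qp}(k)n^{O(1)}$.

**Lemma 8.1.** *We can refine $\Gamma$ by a multiset of $m$ tokens of width at most $k$ in time $\mathrm{qp}(km)$ times a polynomial in the input size.*

**Proof.** Write the tokens as $(s_i,\lambda_iH_i)$. The pair $(s_i,H_i)$ is unchanged by $\Gamma$, so we may treat its values one at a time, in sorted order. For a common value $(s,H)$, consider the set of triples $(v,i,\lambda_i(v))$. The group $\Gamma\times(H\wr\mathrm{Sym}(m))$ acts on such triples with orbits of size at most $k^2m$. Refine it by this set, and project the result to $\Gamma$. ∎

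After refining $\Gamma$ by an object $O$, the image $O^*$ and the resulting coset form a token of width at most $k$. This token can replace $O$ inside any larger object, since the replacement is injective and commutes with $\Gamma$. Tuples are treated entry by entry, and multiplicities can be written into the strings. So it suffices to prove Theorem 2.3 for a *set* of tokens.

### 8.2 Finding an intransitive subgroup

Put $t=\lceil\log k\rceil+9$. The next two lemmas are ingredients of [1].

**Lemma 8.2.** *Let $\Gamma$ act transitively on $A$, where $2\le|A|\le k$. We can find a subgroup $\Gamma'$ of index $\mathrm{qp}(k)$ for which one of the following holds.*

- **(a)** *All orbits of $\Gamma'$ on $A$ have size at most $|A|/2$.*
- **(b)** *$\Gamma'$ is transitive on $A$, and there is an epimorphism $g:\Gamma'\to\mathrm{Alt}(b)$, with $2t^2\le b\le k$, that factors through the action on $A$. There is an equivariant map $a\mapsto S(a)$ from $A$ onto the $s$-subsets of $[b]$, with $1\le s<t$, such that $g(\Gamma'_a)\ge\mathrm{Alt}([b]\setminus S(a))$.*

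**Proof.** Apply (C) to a primitive action on blocks. If its order is at most $E(k)$, or if $b<2t^2$, take its kernel. Otherwise take the preimage of $\mathrm{Alt}(b)^r$. This subgroup is normal, so (a) holds if it is intransitive. If it is transitive, let $g$ be the projection to the first factor. Then $g(\Gamma'_a)$ is proper and has index at most $k$, and the Jordan–Liebeck theorem [9, Theorem 5.2A] gives $S(a)$. These data can be computed as in [1]. ∎

In case (b), for $R\subseteq[b]$ we write
$$A_R=\{a:S(a)\subseteq R\},\qquad A^R=\{a:S(a)\cap R\ne\emptyset\}.$$
If $|T|=t$, then $|A^T|\le|A|st/b\le|A|/2$.

**Lemma 8.3** (Unaffected Stabilizer Lemma [1])**.** *Let $P$ be a permutation group of degree at most $k$, and let $\varphi:P\to\mathrm{Sym}(T)$ be a homomorphism with $|T|=t$. If $\varphi(P_a)\ge\mathrm{Alt}(T)$ for all $a$ in a nonempty set $U$, then $\varphi(P_{(U)})\ge\mathrm{Alt}(T)$.*

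The next lemma concerns an action that may have exponential degree.

**Lemma 8.4.** *Given $H<\Gamma$, we can find a subgroup of index $\mathrm{qp}(k)$ that is intransitive on the coset space $\Omega$ of $H$.*

**Proof.** We recurse on quadruples $(\Gamma,H,M,A)$. Here $A$ is $\Gamma$-invariant, $M$ is normal in $\Gamma$ and transitive on $\Omega$, and $M_{(A)}\le H$. Note that $M_{(A)}$ then acts trivially on $\Omega$. Initially $M=\Gamma$ and $A=[n]$. Each round halves the largest orbit in $A$ and loses a factor $\mathrm{qp}(k)$ in the index. We may always enlarge $H$ to another proper subgroup.

**(1)** *We may assume that $\Gamma$ is transitive on $A$.*

Let $M_i$ be the pointwise stabilizer in $M$ of the first $i$ orbits in $A$. Take the first $i$ with $HM_i\ne\Gamma$. Replace $H,M,A$ by $HM_i$, $M_{i-1}$ and the $i$th orbit.

**(2)** *We may pass to $(\Gamma',H\cap\Gamma',M\cap\Gamma',A)$ for any $\Gamma'$ of index $\mathrm{qp}(k)$.*

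If $\Gamma'$ is intransitive on $\Omega$, we are done. Otherwise, $M\cap\Gamma'$ has at most $|\Gamma:\Gamma'|$ orbits on $\Omega$. If it has more than one, then $(H\cap\Gamma')(M\cap\Gamma')$ is intransitive and has index at most $|\Gamma:\Gamma'|^2$, so again we are done. This proves (2).

Pass to the subgroup of Lemma 8.2. In case (a), the round is over. In case (b), fix $T\subseteq[b]$ of size $t$, and consider the quadruple obtained by passing to $\Gamma_{(T)}$. If the pointwise stabilizer of $A^T$ in $M\cap\Gamma_{(T)}$ is intransitive on $\Omega$, add it to $H\cap\Gamma_{(T)}$ and recurse with $A^T$ in place of $A$.

Otherwise return to $\Gamma$. We know that $M_{(A^T)}$ is transitive on $\Omega$. We may assume that the stabilizer of each $a\in A\setminus A^T$ in $\Gamma_{(T)}$ is also transitive, since it has index $\mathrm{qp}(k)$. Equivalently, $H$ is transitive on the $\Gamma$-orbit of the tuple formed by $a$ and the points of $T$. So the setwise stabilizer of $T$ in $H_a$ induces at least $\mathrm{Alt}(T)$. By Lemma 8.3, the subgroup $N$ of $H$ that stabilizes $T$ and fixes $A\setminus A^T$ pointwise has $g(N)\ne1$.

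The groups $N$ and $M_{(A^T)}$ have disjoint supports in $A$. So their commutators lie in $M_{(A)}$, and they commute on $\Omega$. A group that fixes a point and commutes with a transitive group acts trivially. Hence the normal closure $C$ of $N$ acts trivially on $\Omega$, and $g(C)=\mathrm{Alt}(b)$.

Put $\Gamma_0=\ker g$, so that $\Gamma=\Gamma_0C$. The group $M\cap\Gamma_0$ is transitive on $\Omega$. Indeed, either $g(M)=1$, or $g([M,C])=\mathrm{Alt}(b)$ and so $M=(M\cap\Gamma_0)[M,C]$. The orbits of $\Gamma_0$ on $A$ have size at most $|A|/b$. Recurse on $(\Gamma_0,H\cap\Gamma_0,M\cap\Gamma_0,A)$ to get $K_0$. Then $K_0C$ has the same orbits on $\Omega$ as $K_0$, and its index in $\Gamma$ is at most $|\Gamma_0:K_0|$. ∎

### 8.3 Reading an orbit as words

Let $\Gamma$ be transitive on $\Omega\ni\omega$. A *reading* of $\Omega$ consists of:

- a subgroup $K\le\Gamma$;
- a set $I$ of positions, each with an alphabet, where $K$ acts compatibly on the positions and on the pairs (position, letter);
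- a $K$-equivariant map from $\omega^K$ onto a set $W$ of words indexed by $I$;
- an integer $u$ with $0\le u\le|I|/2$.

We require the following.

- **(R1)** The index $|\Gamma:K|$ and the number of pairs (position, letter) are $\mathrm{qp}(k)$.
- **(R2)** Some of these pairs can be marked so that every $u$-subset of $I$ is the set of marked positions of a word in $W$.
- **(R3)** Every word is determined within $W$ by some $\min(3u,|I|)$ of its letters.
- **(R4)** The number $P=|\Gamma:K|\,|W|$ is at least 2, and every word has at most $|\Omega|/P^{1/24}$ preimages.

We allow $I=\emptyset$ and $u=0$. Such a reading is *plain*, and is specified by $K$ alone.

**Lemma 8.5.** *Given the stabilizer $H<\Gamma$ of $\omega$, we can find a reading of $\Omega$. Here only $\min(3u,|I|)$, and not $u$ itself, needs to be output.*

**Proof.** Let $A$ be the coset space of the subgroup in Lemma 8.4, and let $x$ be an orbit of $H$ on $A$. Then $x\ne A$, so $\omega^\gamma\mapsto x^\gamma$ is a well-defined nonconstant map. Since $|A|=\mathrm{qp}(k)$, we may increase $k$ so that $|A|\le k$.

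For a subgroup $\Gamma_1$ and a $\Gamma_1$-invariant set $X\subseteq A$, let $\nu(\Gamma_1,X)$ be the number of images of $x\cap X$ under $\Gamma_1$. Let $B_0=\mathrm{qp}(k)$ bound a product of $1+\log k$ factors, each $k$ times the index in Lemma 8.2. Put
$$\ell=6\lceil\log B_0\rceil+6t,\qquad B=B_0k^{4\ell^2}.$$

**(1)** *If $\max(2,|\Gamma:\Gamma_1|)\le\nu(\Gamma_1,X)\le B^3$, we have a plain reading.*

Let $K$ stabilize $x\cap X$ in $\Gamma_1$. Then $P\le\nu^2$ and $|\omega^K|\le|\Omega|/\nu$, which proves (1).

Start with $(\Gamma_1,X)=(\Gamma,A)$. Unless (1) applies, we have $\nu(\Gamma_1,X)>B^3$, and we take $\Gamma'\le\Gamma_1$ from Lemma 8.2. The *cells* are the orbits of $\Gamma'$ on $X$ in case (a), and the fibres of $S$ in case (b). If some cell has $\nu\ge B_0$ under its stabilizer in $\Gamma'$, continue with that stabilizer and that cell.

Each step at least halves $X$, so all indices are at most $B_0$. Unless (1) applies, we end with $\nu(\Gamma_1,X)>B^3$, and with $\nu<B_0$ for every cell.

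**(2)** *We are done if a subgroup of $\Gamma'$, of index at most $B$ in $\Gamma$, stabilizes each cell of some family and has $\nu\ge B$ on their union.*

Indeed, adding the cells one at a time gives a union with $B\le\nu\le BB_0$, and (1) applies.

Now (2) settles case (a), and also case (b) when $b\le4\ell^2$. So we are in case (b) with $b>4\ell^2$. Again by (2), we may assume $\nu(\Gamma'_{(R)},X_R)<B$ for all $R$ with $|R|\le4\ell^2$. There are at most $b^{|R|}$ possible preimages of the tuple $R$. Hence:

**(3)** *For $|R|\le4\ell^2$, the sets $x^\gamma$ with $\gamma\in\Gamma'$ have at most $B^2$ different intersections with $X_R$.*

Let $H'$ stabilize $x\cap X$ in $\Gamma'$. Starting from $R=\emptyset$, repeatedly add to $R$ a point from a smallest orbit of $g(H')_{(R)}$ on $[b]\setminus R$. Stop as soon as one of the following cases occurs.

**Case A.** *The group $g(H')_{(R)}$ has an orbit $U$ on $I=[b]\setminus R$ with $\ell\le|U|\le|I|/2$.*

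Take $K=\Gamma'_{(R)}$ and $u=|U|$. Map $\omega^\gamma$ to the indicator word of $U^{g(\gamma)}$. Then (R1)–(R3) are immediate.

**Case B.** *The group $g(H')_{(R)}$ is $\mathrm{Alt}([b]\setminus R)$.*

Let $\mathcal Y$ be the orbit of $x\cap X$ under $\Gamma'_{(R)}$. Then $|\mathcal Y|>B^2$, and $\ker g$ is already transitive on $\mathcal Y$. Choose $F\subseteq[b]\setminus R$ of size $s$. Put $K=\Gamma'_{(R\cup F)}$ and $I=[b]\setminus(R\cup F)$. The word of $y\in\mathcal Y$ has the letter $y\cap X_{R\cup F\cup\{i\}}$ at position $i$. By (3), (R1) holds. The stabilizer in $K$ of each word induces $\mathrm{Alt}(I)$.

For a $t$-subset $T$ of $I$, apply Lemma 8.3 to $g^{-1}(\mathrm{Alt}(T))$. We get a group $N_T\le K$ that induces $\mathrm{Alt}(T)$ and fixes $X\setminus X^T$ pointwise. It changes letters only at positions in $T$.

We claim that some $N_T$ moves some word. Suppose not. These groups generate a group that is transitive on $I$ and fixes every word. So two words that agree at one position agree everywhere. By the invariance of $\mathcal Y$ under $\Gamma'_{(R)}$, this holds for every choice of $F$. Thus if two members of $\mathcal Y$ agree on $X_{R\cup F'}$ for one $(s+1)$-set $F'$ disjoint from $R$, they agree for all such $F'$, and are equal. By (3), $|\mathcal Y|\le B^2$, a contradiction.

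So two words differ in exactly $e$ positions, for some $1\le e\le t$. By symmetry, every word can be changed within $W$ on exactly any prescribed $e$-set. Fix one word, and mark all letters that differ from its letters. Let $u$ be the largest multiple of $e$ that is at most $|I|/2$. Successive changes on disjoint sets give (R2). Also $u\ge\ell$ and $3u\ge|I|$, which gives (R3).

In Cases A and B we have $|W|\ge\binom{|I|}{\ell}\ge b^{\ell/2}$ and $|\Gamma:K|\le B_0b^{2\ell}\le b^{3\ell}$. So $P\le|W|^7$, and (R4) holds.

**Case C.** *We reach $|R|=\ell$.*

A 6-transitive group contains the alternating group [4]. Since Cases A and B did not occur, among any six consecutive points at least one came from an orbit of size less than $\ell$. For $K=\Gamma'_{(R)}$ we get
$$\frac{|\omega^K|}{|\Omega|}\le\frac{|H':H'\cap K|}{|\Gamma':K|}\le\Big(\frac{\ell}{b-\ell}\Big)^{\ell/6}\le b^{-\ell/12}.$$
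Since $|\Gamma:K|\le b^{2\ell}$, this is a plain reading. ∎

### 8.4 Many tokens

**Proof of Theorem 2.3.** Let $\mathcal J$ be a set of $m\ge2$ tokens. Refine $\Gamma$ by each token separately, using Lemma 8.1. If the tokens lie in several $\Gamma$-orbits, treat the corresponding subsets recursively, one after another, in the order of their selected images.

Otherwise $\mathcal J\subseteq\Omega=\omega^\Gamma$, where $\omega$ is the common selected image. Find a reading of $\Omega$. Every coset $K\gamma$ carries a translated copy of it, defined on $\omega^{K\gamma}$. A *pattern of order $r$* consists of a coset and of prescribed letters at $r$ positions of its copy. A pattern specifies a subset of $\Omega$, and its *count* is the number of tokens of $\mathcal J$ in that subset.

Let $O_r$ record the counts of all patterns of order at most $r$. We store it as an acyclic digraph, in the manner of Luks's dynamic programming over subsets [22]. The root lists the cosets. Each pattern with positive count has a node, which lists its count and its extensions by one letter, each labelled by the added pair (position, letter).

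We temporarily add the cosets and their pairs (position, letter) to the ground set. By (R1), all orbits and all lists have size $\mathrm{qp}(k)$. So Lemma 8.1, applied once per node, refines $\Gamma$ by $O_r$.

Do this for $r=0,1,\dots,\min(3u,|I|)$. If some $O_r$ is not $\Gamma$-invariant, we obtain a coset of a proper subgroup, and restart with it. There are at most $\log n!$ restarts.

**(1)** *Every $O_r$ that we construct has $\mathrm{qp}(k)\,m^4$ nodes.*

*Proof.* We may assume $r\ge1$, so $O_{r-1}$ is invariant. Averaging over $\Gamma$ shows that each pattern of order less than $r$ has count $m$ times its proportion of $\Omega$. So $\mathcal J\cap\omega^K$ is nonempty, and on any $r-1$ positions its words have the same distribution as a uniform word of $W$.

We now use the standard bound for orthogonal arrays and designs [29, 30]. Put $j=\min(u,\lfloor(r-1)/2\rfloor)$. For each $j$-subset of $I$, take the function on $W$ indicating that all its positions are marked. These $\binom{|I|}j$ functions are linearly independent, by (R2) and the full rank of inclusion matrices [12]. The square of any linear combination has the same mean on $W$ as on the words of $\mathcal J\cap\omega^K$. So the functions remain independent on those words, and $\binom{|I|}j\le m$.

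Since $r\le3j+2$, there are at most $(|I|+1)^5m^3$ sets of at most $r$ positions. For each coset, each such set supports at most $m$ patterns with positive count. □

Suppose finally that $O_r$ is invariant for $r=\min(3u,|I|)$. A *link* is the set of tokens of $\mathcal J$ that have a given word in the copy for a given coset. There are $P$ links, and they cover $\mathcal J$. By (R3), (R4) and averaging, each is nonempty and has at most $m/P^{1/24}$ tokens.

Refine $\Gamma$ by each link recursively. Attach the resulting token to every node of $O_r$ whose pattern determines the word of that link. The new object determines $\mathcal J$, and is obtained from $\mathcal J$ equivariantly. So refining by it, again with Lemma 8.1, refines $\Gamma$ by $\mathcal J$.

The running time satisfies
$$T(m)\le \alpha m^{c_0}+\max\Big\{\sum_iT(m_i),\ P\cdot T\big(m/P^{1/24}\big)\Big\}.$$
Here $c_0$ is absolute, $\alpha$ is $\mathrm{qp}(k)$ times a polynomial in $n$ and the token size, the $m_i<m$ sum to $m$, and $P\ge2$. Induction gives $T(m)\le\alpha m^{\max(c_0+1,\,48)}$. ∎
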